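\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoreme}{Th\'eor\`eme}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Sharp bilinear estimates for the Laplace spectral projectors\\ of rough metrics\\[2mm]
\large Estimations bilin\'eaires optimales pour les projecteurs spectraux\\
du laplacien d'une m\'etrique peu r\'eguli\`ere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the sharp bilinear $L^2$ estimate for the spectral projectors of a metric of class $C^s$,
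for every $1\le s\le2$ and in every dimension $d\ge2$, with no logarithmic loss. The bound of Burq,
G\'erard and Tzvetkov holds, without its logarithm, for $C^{1,1}$ metrics if $d=3$. If $d\ge4$ it
holds for all Lipschitz metrics, and hence on manifolds with boundary. We also obtain the optimal
$L^q$ bounds for Lipschitz metrics, conjectured by Koch, Smith and Tataru, for all $q$ if $d\le4$
and for $q\ge4$ if $d\ge5$.

\medskip\noindent{\bf R\'esum\'e.}
On \'etablit l'estimation bilin\'eaire optimale, sans perte logarithmique, pour les projecteurs
spectraux d'une m\'etrique de classe $C^s$, $1\le s\le2$, en toute dimension. La m\'ethode fournit
aussi de nouvelles bornes $L^q$ optimales.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}
On munit une vari\'et\'e ferm\'ee $M$ de dimension $d\ge2$ d'une m\'etrique de classe $C^s$,
$1\le s\le 2$ (lipschitzienne si $s=1$, $C^{1,1}$ si $s=2$). On pose
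$\chi_\lambda=\chi(\sqrt{-\Delta}-\lambda)$, o\`u $\chi\in\mathcal S(\R)$.
\begin{theoreme}
Pour $1\le\lambda\le\mu$, on a
\[
\|\chi_\lambda f_1\,\chi_\mu f_2\|_{L^2(M)}\le
C\lambda^{\max\left(\frac{d-2}2,\frac{d-1}{2+s}\right)}\|f_1\|_{L^2(M)}\|f_2\|_{L^2(M)},
\]
et l'exposant est optimal dans la classe des m\'etriques $C^s$.
\end{theoreme}
Le cas des m\'etriques $C^\infty$ est d\^u \`a Burq, G\'erard et Tzvetkov \cite{BGT04,BGT05}, et \`a
Gan, Zhang et Zhu \cite{GZZ} pour la suppression du logarithme en dimension $3$. La preuve
ci-dessous n'utilise pas de param\'etrix. Le produit est vu comme la trace diagonale d'une solution
d'un probl\`eme \`a deux corps, et chaque bloc dyadique en fr\'equence relative est contr\^ol\'e par un
commutateur positif. Dans les deux cas critiques $(d,s)=(3,2)$ et $(4,1)$, la convexit\'e de la
vari\'et\'e caract\'eristique rend ces blocs presque orthogonaux.

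\section{Introduction}
Let $M$ be a closed smooth manifold of dimension $d\ge2$, and let $1\le s\le2$. We equip $M$ with a
Riemannian metric $g$ of class $C^s$, which means Lipschitz if $s=1$ and $C^{1,s-1}$ if $s>1$, and
we denote by $\Delta$ its Laplace operator. For smooth $g$, Burq, G\'erard and Tzvetkov \cite{BGT04}
bounded the product of two spectral clusters in terms of the lower frequency alone. We determine
what this bound becomes for every $d$ and $s$.

\begin{theorem}\label{th1}
Let $\chi\in\mathcal S(\R)$ and $\chi_\lambda=\chi(\sqrt{-\Delta}-\lambda)$. There is a constant $C$
such that, whenever $1\le\lambda\le\mu$,
\begin{equation}\label{bilin}
\|\chi_\lambda f_1\,\chi_\mu f_2\|_{L^2(M)}\le C\Lambda_s(d,\lambda)\|f_1\|_{L^2(M)}\|f_2\|_{L^2(M)},
\end{equation}
where
\[
\Lambda_s(d,\lambda)=\lambda^{\max\left(\frac{d-2}2,\frac{d-1}{2+s}\right)}=
\begin{cases}
\lambda^{\frac1{2+s}}&\text{if }d=2,\\
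\lambda^{\frac2{2+s}}&\text{if }d=3,\\
\lambda^{\frac{d-2}2}&\text{if }d\ge4.
\end{cases}
\]
For every $d$ and $s$, this bound is optimal in the class of $C^s$ metrics. In addition, for
$1\le\lambda\le\mu\le\nu$,
\begin{equation}\label{trilin}
\|\chi_\lambda f_1\,\chi_\mu f_2\,\chi_\nu f_3\|_{L^2(M)}\le
C\lambda^{\frac{d-1}2}\Lambda_s(d,\mu)\prod_{j=1}^3\|f_j\|_{L^2(M)}.
\end{equation}
\end{theorem}

The double of a smooth manifold with boundary, formed in normal coordinates, carries a Lipschitz
metric. Dirichlet and Neumann eigenfunctions extend to eigenfunctions of the double by odd and even
reflection (see \cite{SS07,BSS}). This gives the following consequence.

\begin{corollary}\label{cor}
On a smooth compact Riemannian manifold with boundary, with Dirichlet or Neumann conditions,
\eqref{bilin} and \eqref{trilin} hold with $s=1$. In particular, if $d\ge4$, the bilinear bound is
$\lambda^{(d-2)/2}$, as in the absence of a boundary.
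\end{corollary}

The proof also yields new linear estimates.

\begin{theorem}\label{th2}
Let $q_s=\frac{2(d+2/s)}{d-1}$. For $\lambda\ge1$,
\begin{equation}\label{lin}
\|\chi_\lambda f\|_{L^q(M)}\le C\lambda^{\frac{d-1}2-\frac dq}\|f\|_{L^2(M)},
\qquad \max(4,q_s)\le q\le\infty .
\end{equation}
If $d\le2+2/s$, so that $q_s\ge4$, then also
\begin{equation}\label{lin2}
\|\chi_\lambda f\|_{L^q(M)}\le C\lambda^{\frac{2(d-1)}{2+s}\left(\frac12-\frac1q\right)}\|f\|_{L^2(M)},
\qquad 2\le q\le q_s .
\end{equation}
All these exponents are optimal.
\end{theorem}

For smooth metrics, \eqref{bilin} with $s=2$ is due to Burq, G\'erard and Tzvetkov
\cite{BGT04,BGT05}, up to a factor $\log^{1/2}\lambda$ when $d=3$. This factor was removed on
$\mathbb S^3$ by Deng, Zhang and Zhao \cite{DZZ}, and for all smooth metrics by Gan, Zhang and Zhu
\cite{GZZ}, who also found the sharp multilinear $L^p$ bounds in the smooth case. Theorem~\ref{th1}
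gives the same bilinear bound for $C^{1,1}$ metrics if $d=3$, which is the exact threshold in the
scale $C^s$, and for Lipschitz metrics if $d\ge4$. In these cases \eqref{trilin} coincides with the
sharp smooth bound of \cite{GZZ}, which implies the bound $(\lambda\mu)^{(2d-3)/4}$ of \cite{BGT04}.
For Lipschitz metrics and for manifolds with boundary, Blair, Smith and Sogge \cite{BSS} treated
$d=2,3$. They obtained the exponents $1/3$ and $2/3$, the latter with a logarithmic loss.

Sogge's linear estimates \cite{So} were extended to $C^{1,1}$ metrics by Smith \cite{Sm1}. For $s<2$,
Smith \cite{Sm2} proved \eqref{lin2} for $q\le\frac{2(d+1)}{d-1}$, as well as \eqref{lin} for
$q=\infty$. Below Lipschitz regularity even this last bound breaks down \cite{KST1}. For $s=1$, Koch,
Smith and Tataru \cite{KST2} conjectured \eqref{lin} for $q\ge q_1$ and \eqref{lin2} for $q\le q_1$.
They proved this for $d=2$ up to logarithms, with a loss $(\log\lambda)^{3/2}$ at $q=8$, and for
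$d\ge3$ in the range $q>\frac{6d-2}{d-1}$. Theorem~\ref{th2} settles the conjecture, endpoints
included, for $d=2,3,4$, and extends the range to $q\ge4$ for $d\ge5$. For smooth manifolds with
boundary, linear bounds of this type were proved by Smith and Sogge \cite{SS07}.

The argument uses no parametrix. After a reduction to a first order equation, as in
\cite{Sm1,KST2}, we estimate the product by a positive commutator in the relative position of its
two factors. This is a microlocal form of the interaction Morawetz and bilinear virial identities
of \cite{CKSTT,PV}, which Ifrim and Tataru \cite{IT} have applied to quasilinear flows. Estimating
small angles pointwise and large angles in $L^2$ is an idea found in \cite{KST2}. The centre of mass
frequency, the relative energy, and the role of convexity in removing the logarithm appear in
\cite{GZZ}, there within a change of variables in a smooth oscillatory integral.

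Some questions are left open. We do not obtain the sharp linear bound for
$\frac{2(d+1)}{d-1}<q<4$ when $d>2+2/s$ and $s<2$. We do not claim that \eqref{trilin} is optimal
when $d<2+2/s$; for $d=2$ it is weaker than the trilinear bounds of \cite{BGT04,BSS}. Nor do we
claim that Corollary~\ref{cor} is optimal for $d=3$.

\section{Bilinear Estimates}
We put $n=d-1$, $D=-i\partial$ and $\jb x=(1+|x|^2)^{1/2}$, and we normalize the $f_j$ in $L^2$.
The spectrum of a function on a Euclidean space is the support of its Fourier transform. Constants
never depend on $\lambda$, $\mu$ or the dyadic parameter $\sigma$ introduced below.

By a \emph{symbol} we mean a function $b(y,\xi)$, smooth in $\xi$ and vanishing for $\xi$ outside a
fixed ball, all of whose $\xi$-derivatives are bounded and Lipschitz in $y$. Then
$b=\int k(y,p)e^{ip\cdot\xi}dp$, where the supremum and Lipschitz norms of $k(\cdot,p)$ decay
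rapidly in $p$, and
\[
b(y,D/\lambda)u(y)=\int k(y,p)\,u(y+p/\lambda)\,dp .
\]
The commutator of a Lipschitz function with translation by $p/\lambda$ is $O(|p|/\lambda)$. Hence
these operators are bounded on every $L^r$, and
\begin{equation}\label{calc}
b(y,D/\lambda)\,b'(y,D/\lambda)=(bb')(y,D/\lambda)+O(\lambda^{-1}),\qquad
b(y,D/\lambda)^*=\overline b(y,D/\lambda)+O(\lambda^{-1}).
\end{equation}
Symbols may also depend, in a Lipschitz way, on a parameter $t$.

We cover $M$ by finitely many charts, in each of which $(g^{ij})$ is the restriction of a $C^s$
matrix on $\R^d$ that is uniformly $\delta_0$-close to the identity. Here $\delta_0$ is small and
depends only on $d$. We fix one chart and a smooth cutoff $\varphi$ supported in it, and set
$P_\lambda=\lambda^{-2}g^{ij}D_iD_j-1$.

\begin{lemma}\label{le1}
There are unit vectors $\Omega_1,\dots,\Omega_J$, depending only on $d$, such that
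$U=\varphi\chi_\lambda f_1$ splits as $U^e+\sum_jU_j$, where $U_j$ has spectrum in the ball
$B(\lambda\Omega_j,\lambda/25)$ and
\[
\|U^e\|_{L^2}\ls\lambda^{-1},\qquad \|U^e\|_{L^\infty}\ls\lambda^{\frac d2-1},\qquad
\|U_j\|_{L^2}+\lambda\|P_\lambda U_j\|_{L^2}\ls1 .
\]
\end{lemma}

\begin{proof}
Since $g$ is comparable to a smooth metric, Nash's bound
$\|e^{t\Delta}\|_{L^2\to L^\infty}\ls1+t^{-d/4}$ holds \cite[Chapter 2]{Da}. Thus
$(1-\lambda^{-2}\Delta)^{-d}$ maps $L^2$ to $L^\infty$ with norm $O(\lambda^{d/2})$, and the spectral
theorem gives
\[
\|\chi_\lambda f_1\|_{L^r}+\lambda^{-1}\|(\Delta+\lambda^2)\chi_\lambda f_1\|_{L^r}
\ls\lambda^{\frac d2-\frac dr},\qquad 2\le r\le\infty .
\]
Let $r\in\{2,d\}$ and $\|U\|_{r,\lambda}=\sum_{i\le2}\lambda^{-i}\|\nabla^iU\|_{L^r}$. In coordinates,
$\Delta-g^{ij}\partial_i\partial_j$ is a first order operator with bounded coefficients, and the
elliptic estimate $\|u\|_{W^{2,r}}\ls\|\Delta u\|_{L^r}+\|u\|_{L^r}$ holds
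\cite[Chapters 8 and 9]{GT}. Therefore
\begin{equation}\label{adm}
\|U\|_{r,\lambda}+\lambda\|P_\lambda U\|_{L^r}\ls\lambda^{\frac d2-\frac dr}.
\end{equation}
Choose $b_j\in C_0^\infty(B(\Omega_j,1/25))$ with sum $1$ near the unit sphere, and put
$U_j=b_j(D/\lambda)U$. The commutator of $b_j(D/\lambda)$ with a Lipschitz function is
$O(\lambda^{-1})$ on $L^r$, so $U_j$ and $U^e=U-\sum U_j$ also satisfy \eqref{adm}. By Mikhlin's
theorem,
\[
\|U^e\|_{r,\lambda}\le C_d\|(\lambda^{-2}|D|^2-1)U^e\|_{L^r}
\le C_d\|P_\lambda U^e\|_{L^r}+C_d'\delta_0\|U^e\|_{r,\lambda}.
\]
For small $\delta_0$ this gives $\|U^e\|_{r,\lambda}\ls\lambda^{d/2-d/r-1}$. We conclude by the
rescaled Sobolev inequality $\|U^e\|_{L^\infty}\ls\lambda\|U^e\|_{d,\lambda}$.
\end{proof}

We split $U'=\varphi\chi_\mu f_2$ in the same way. Since $\|U_j\|_{L^\infty}\ls\lambda^{d/2}$ by
Bernstein's inequality,
\[
\|U^eU'\|_{L^2}+\sum_j\|U_j\,U'^e\|_{L^2}\ls\lambda^{\frac d2-1}+\lambda^{\frac d2}\mu^{-1}
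\ls\Lambda_s(d,\lambda).
\]
It remains to estimate $uv$, where $u=U_j$ and $v=U'_l$. Replacing $v$ by $\overline v$ if necessary,
we may assume that the two unit vectors involved make an angle at most $\pi/2$. We rotate the
coordinates, written $(t,x)\in\R\times\R^n$, so that their bisector is the negative $t$-axis. Both
balls of radius $1/25$ then lie in $\{(\tau,\xi):\tau\le-1/2,\ |\xi|\le3/4\}$.

\begin{lemma}\label{le2}
There is a real symbol $a(t,x,\xi)$, all of whose $\xi$-derivatives are $C^s$ in $(t,x)$, whose
Hessian $a''$ in $\xi$ satisfies
\begin{equation}\label{convex}
a''(t,x,\xi)\ge\tfrac12\,\mathrm{Id}\qquad\text{for }|\xi|\le5/6,
\end{equation}
and such that
\begin{equation}\label{first}
\|u\|_{L^2}+\|u\|_{L^\infty_tL^2_x}+\|(D_t-\lambda a(t,x,D_x/\lambda))u\|_{L^2}\ls1 .
\end{equation}
The same estimate holds for $v$, with $\mu$ in place of $\lambda$ and the same $a$.
\end{lemma}

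\begin{proof}
For $|\xi|\le9/10$ the symbol $P(t,x,\tau,\xi)$ of $P_\lambda$ factors as
$g^{00}(\tau-a_-)(\tau-a_+)$, where $a_\pm$ is $O(\delta_0)$-close to $\pm\sqrt{1-|\xi|^2}$ in
$C^2_\xi$. Let $a$ be $a_-$ multiplied by a cutoff supported in $|\xi|<9/10$ and equal to $1$ near
$|\xi|\le5/6$. Then \eqref{convex} holds. Take $b\in C_0^\infty(\{\tau<0,\ |\xi|<5/6\})$ equal to $1$ on
the two balls. We have
\[
(\tau-a)b^2=\frac{b}{g^{00}(\tau-a_+)}\cdot Pb ,
\]
and both factors are symbols. So \eqref{calc} and Lemma~\ref{le1} show that
$f=(D_t-\lambda a(t,x,D_x/\lambda))u$ is $O(1)$ in $L^2$. Since $a$ is real, \eqref{calc} also gives
$|\partial_t\|u(t)\|_{L^2}^2|\ls\|u(t)\|_{L^2}^2+\|f(t)\|_{L^2}^2$, which we integrate in $t$.
\end{proof}

Bernstein's inequality in $x$ now gives $\|u\|_{L^\infty}\ls\lambda^{n/2}$. Together with
Lemma~\ref{le1}, this recovers Smith's bound
\begin{equation}\label{sup}
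\|\chi_\lambda f_1\|_{L^\infty}\ls\lambda^{\frac{d-1}2}.
\end{equation}
Consequently \eqref{trilin} follows from \eqref{bilin}, and in proving \eqref{bilin} we may assume
that $\lambda$ is large.

\medskip
We now pass to a two-body problem. Let
\[
F(t,x,y)=u(t,x)v(t,y),\qquad
\LL=D_t-\lambda a(t,x,D_x/\lambda)-\mu a(t,y,D_y/\mu).
\]
By \eqref{first} and \eqref{calc}, in $L^2(\R^{1+2n})$ we have
\begin{equation}\label{two}
\|F\|+\|\LL F\|\ls1,\qquad \LL^*-\LL=O(1).
\end{equation}
We regard $\lambda$ and $\mu$ as masses and set
\[
N=\lambda+\mu,\quad \alpha=\frac\lambda N,\quad\beta=\frac\mu N,\quad
m=\beta\lambda=\alpha\mu\in[\lambda/2,\lambda],\qquad X=\alpha x+\beta y,\quad z=x-y .
\]
This change of variables preserves Lebesgue measure. We view $F$ as a function of $z\in\R^n$ with
values in $H=L^2(\R^{1+n}_{t,X})$. We write $|\cdot|_H$ for the norm of $H$ and $\|\cdot\|$ for that of
$L^2(\R^n;H)$. The quantity to be estimated is $\|uv\|_{L^2}=|F(0)|_H$. If $\Xi$ and $\zeta$ are the
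frequency variables associated with $D_X/N$ and $D_z/m$, those associated with $D_x/\lambda$ and
$D_y/\mu$ are $\Xi+\beta\zeta$ and $\Xi-\alpha\zeta$. The spectrum of $F$ is therefore a compact set on
which
\begin{equation}\label{spec}
|\Xi+\beta\zeta|\le3/4,\qquad|\Xi-\alpha\zeta|\le3/4 .
\end{equation}

Write $a=\int k(t,x,p)e^{ip\cdot\xi}dp$. Let $S_p$ be translation by $p/N$ in $X$, and let $T_p$ be
translation by $p$ in $z$. Translation by $p/\lambda$ in $x$ is $S_pT_{p/\lambda}$, and translation by
$p/\mu$ in $y$ is $S_pT_{-p/\mu}$. With $k_p=k(t,X,p)$, put
\begin{gather*}
\delta^1_p=\lambda(T_{p/\lambda}-1),\qquad \delta^2_p=\mu(T_{-p/\mu}-1),\\
\ell^1_p=k(t,X+\beta z,p)-k_p,\qquad \ell^2_p=k(t,X-\alpha z,p)-k_p,\qquad
V_p=\lambda\ell_p^1+\mu\ell_p^2 .
\end{gather*}
Expanding $(k_p+\ell^1_p)(\lambda+\delta^1_p)$ and $(k_p+\ell^2_p)(\mu+\delta^2_p)$ gives the exact
identity $\LL=L-K-V-W$, where
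\begin{align*}
L&=D_t-Na(t,X,D_X/N),& K&=\int k_p(\delta_p^1+\delta_p^2)S_p\,dp,\\
V&=\int V_pS_p\,dp,& W&=\int(\ell^1_p\delta^1_p+\ell^2_p\delta^2_p)S_p\,dp .
\end{align*}
The operators $L$ and $K$ commute with functions of $D_z$, while $L$ and $V$ commute with functions
of $z$. Each $\delta^j_p$ is $\pm p\cdot\nabla_z$ composed with an average of translations in $z$. The
choice of the centre of mass produces the cancellation
\[
\nabla_zV_p=m\big(\nabla_xk(t,X+\beta z,p)-\nabla_xk(t,X-\alpha z,p)\big).
\]
Hence, for a rapidly decreasing function $\varpi=\varpi(p)$,
\begin{equation}\label{coef}
\begin{gathered}
|\ell^j_p|\le\varpi|z|,\qquad|\nabla_z\ell_p^j|\le\varpi,\qquad
|V_p|\le\varpi m|z|^s,\qquad|\nabla_zV_p|\le\varpi m|z|^{s-1},\\
|\nabla_zV_p(z)-\nabla_zV_p(z')|\le\varpi m|z-z'|^{s-1}\quad\text{if }s>1 .
\end{gathered}
\end{equation}

Next we decompose the relative frequency. Let $\psi_0\in C_0^\infty(B(0,2))$, with $0\le\psi_0\le1$, be
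equal to $1$ on $B(0,1)$. Let $\eps\in(0,1/60]$ be a constant, to be fixed later. We write
$\psi_0(w)-\psi_0(2w)$ as a finite sum of smooth functions $\psi$, each supported in a set
$\{1/2\le|w|\le2\}\cap B(w_*,\eps)$ with $1/2\le|w_*|\le2$. With
\[
\sigma_0=m^{\frac2{2+s}},\qquad \sigma\in\{2\sigma_0,4\sigma_0,\dots\},\qquad
\psi_\sigma=\psi(D_z/\sigma),\qquad F_\sigma=\psi_\sigma F,
\]
we have
\begin{equation}\label{dec}
F=\psi_0(D_z/\sigma_0)F+\sum_\psi\sum_\sigma F_\sigma .
\end{equation}
By \eqref{spec}, only those $\sigma$ with $\theta:=\sigma/m\le3$ contribute, and we keep only these. From
now on one function $\psi$ is fixed. We measure $F_\sigma$ near $z=0$ by the norm
\[
\|G\|_\sigma=\sigma^{n/2}\|\jb{\sigma z}^{-2}G\| .
\]
For this norm $T_{p/\sigma}$ is $O(\jb p^2)$, so $b(D_z/\sigma)$ is bounded whenever $b\in C_0^\infty$. If
the spectrum of $G$ in $z$ lies in the ball of radius $4\sigma$, the reproducing formula gives
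\begin{equation}\label{trace}
|G(0)|_H\ls\|G\|_\sigma\le\sigma^{n/2}\|G\| .
\end{equation}
Finally, we set
\[
\varrho=1+\frac1s-\frac d2,\qquad
B_\sigma=m^{1/s}\sigma^{-\varrho}=\big(\sigma^{n-1}\theta^{-2/s}\big)^{1/2},
\qquad\text{so that}\qquad B_{\sigma_0}=\sigma_0^{n/2},\quad B_m=m^{\frac{n-1}2}.
\]
The theorem rests on the following two propositions.

\begin{proposition}\label{pr1}
If $\eps$ is small enough, then $\|F_\sigma\|_\sigma\le c_\sigma B_\sigma$ with $\sum_\sigma c_\sigma^2\ls1$.
\end{proposition}

\begin{proposition}\label{pr2}
If $\varrho=0$, then $\big|\sum_\sigma F_\sigma(0)\big|_H\ls\sigma_0^{n/2}$.
\end{proposition}

We first deduce \eqref{bilin} from them. By \eqref{trace}, the first term of \eqref{dec}
contributes $O(\sigma_0^{n/2})$ to $|F(0)|_H$, and $\sigma_0^{n/2}=m^{(d-1)/(2+s)}$. If $\varrho\ne0$,
Proposition~\ref{pr1} bounds the other terms by a geometric series,
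\[
\sum_\sigma B_\sigma\ls B_{\sigma_0}+B_m\ls\Lambda_s(d,\lambda).
\]
If $\varrho=0$, that is, if $(d,s)=(3,2)$ or $(4,1)$, we use Proposition~\ref{pr2} instead. This proves
\eqref{bilin}. \qed

\medskip
To prove Proposition~\ref{pr1}, we first check that $F_\sigma$ almost solves the equation in a ball
of radius comparable to
\[
R=R_\sigma=\eps\theta^{2/s}.
\]
Note that
\begin{equation}\label{scales}
R\le3\eps\theta,\qquad \frac{mR}\theta=\eps^s\sigma R^{1-s},\qquad
\sigma R=\eps(\sigma/\sigma_0)^{1+2/s}.
\end{equation}

\begin{lemma}\label{le3}
We have $\sum_\sigma(R_\sigma/\theta)^2\,\|\mathbf 1_{|z|\le2R_\sigma}\LL F_\sigma\|^2\ls1$.
\end{lemma}

\begin{proof}
We use the commutator theorem of Calder\'on and Coifman--Meyer \cite{CM} (see also
\cite[\S3.6]{Ta}). It states that if $|\nabla^iA(\xi)|\le C_i\jb\xi^{1-i}$ for all $i$, and $\ell$ is
Lipschitz, then $[\ell,A(D)]$ has norm at most $C\|\nabla\ell\|_{L^\infty}$ on $L^2(\R^n)$, where $C$
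depends only on $n$ and finitely many $C_i$. Take $A(\xi)=\sum_\sigma\pm\sigma\psi(\xi/\sigma)$ and
average over the signs. This gives
\begin{equation}\label{sq}
\sum_\sigma\sigma^2\|[\ell,\psi_\sigma]G\|^2\ls\|\nabla_z\ell\|_{L^\infty}^2\|G\|^2 ,
\end{equation}
and the same holds with $w_j\psi(w)$ in place of $\psi(w)$. We apply these bounds for fixed $(t,X)$
and $p$. We then integrate in $(t,X)$ and use Minkowski's inequality in $p$.

We have
\[
\LL F_\sigma=\psi_\sigma\LL F-[W,\psi_\sigma]F-[V,\psi_\sigma]F .
\]
The first term is square summable by Plancherel's theorem. So is the second, by \eqref{coef},
\eqref{sq} and the identity
$[\ell,\psi_\sigma]\partial_jG=[\ell,\psi_\sigma\partial_j]G+\psi_\sigma((\partial_j\ell)G)$. Since
$R/\theta\ls1$, only the third term remains.

If $s=1$, then $R/\theta=\eps\sigma/m$ and $|\nabla_zV_p|\le\varpi m$, so \eqref{sq} applies again. If
$s>1$, we insert
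\[
V_p(z)-V_p(z')=\nabla_zV_p(z)\cdot(z-z')+O(\varpi m|z-z'|^s)
\]
in the kernel of $[V_p,\psi_\sigma]$, and obtain
\[
\|\mathbf 1_{|z|\le2R}[V_p,\psi_\sigma]G\|\ls
\varpi m\big(R^{s-1}\sigma^{-1}\|(\nabla\psi)(D_z/\sigma)G\|+\sigma^{-s}\|G\|\big).
\]
By \eqref{scales}, after multiplication by $R/\theta$ the right hand side is at most
\[
C\varpi\big(\|(\nabla\psi)(D_z/\sigma)G\|+(\sigma R)^{1-s}\|G\|\big).
\]
This is square summable, because $\sigma R$ grows geometrically.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr1}]
Put $\kappa=\eps\sigma$. By \eqref{scales} there are $O_\eps(1)$ values of $\sigma$ with $\kappa R<1$. For
these, $B_\sigma$ is comparable to $\sigma^{n/2}$ and the trivial bound in \eqref{trace} suffices. We
therefore assume $\kappa R\ge1$. Since $R\le1$, we then have
\begin{equation}\label{small}
\frac1\mu\le\frac1\lambda\le\frac\kappa\lambda\le\eps\theta\le1 .
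\end{equation}
Until $\eps$ is fixed, all constants in this proof are independent of $\eps$.

\emph{The multiplier.} With $e=w_*/|w_*|$, define
\[
h(z)=\arctan(\kappa\,e\cdot z)\,\psi_0(z/R),\qquad
\omega(z)=\kappa\jb{\kappa\,e\cdot z}^{-2}\psi_0(z/R)+\frac1R,\qquad
I=\int\omega(z)|F_\sigma(z)|_H^2\,dz .
\]
Direct computation, using $1/R\le\kappa$ and $|\psi_0((z+y)/R)-\psi_0(z/R)|\le C|y|/R$, gives
\begin{equation}\label{weight}
|\nabla h-\omega e|\le\frac CR,\qquad|\nabla h|\le C\omega,\qquad|\nabla^2h|\le C\kappa\omega,\qquad
\omega(z+y)\le C\jb{\kappa y}^2\omega(z).
\end{equation}
In particular $T_y$ has norm $O(\jb{\kappa y})$ on $L^2(\omega\,dz;H)$. Since $h$ is real, bounded and
supported in $|z|\le2R$, \eqref{two} gives
\begin{equation}\label{upper}
|\jb{[\LL,h]F_\sigma,F_\sigma}|\le C\|\mathbf 1_{|z|\le2R}\LL F_\sigma\|\,\|F_\sigma\|+C\|F_\sigma\|^2 .
\end{equation}
We now bound the left hand side from below, using $[\LL,h]=-[K,h]-[W,h]$.

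\emph{The error terms.} By Taylor's formula, \eqref{small} and \eqref{weight},
\[
[\delta^1_p,h]=h_p^1\,T_{p/\lambda},\qquad[\delta^2_p,h]=h^2_p\,T_{-p/\mu},\qquad
|h_p^1-p\cdot\nabla h|+|h_p^2+p\cdot\nabla h|\le C\eps\theta\jb p^4\omega .
\]
The functions $h^j_p(z)$ are $O(\jb p^4\omega)$, and on their supports
$|z|\le2R+|p|/\lambda\le7\eps\theta\jb p$. Since $|\ell^j_p|\le\varpi|z|$, it follows that
\[
\jb{[W,h]F_\sigma,F_\sigma}=O(\eps\theta I).
\]
Likewise, up to an error $O(\eps\theta I)$ in $\jb{[K,h]F_\sigma,F_\sigma}$, we may replace $[K,h]$ by
\begin{equation}\label{main}
\int k_p\,(p\cdot\nabla h)\,\Theta_p(D_z/m)\,S_p\,dp,\qquad
\Theta_p(\zeta)=e^{i\beta p\cdot\zeta}-e^{-i\alpha p\cdot\zeta}.
\end{equation}
Let $\zeta_*=\theta w_*$. On the spectrum of $F_\sigma$ we have $|\zeta-\zeta_*|\le\eps\theta$. Hence
$\Theta_p(D_z/m)-\Theta_p(\zeta_*)$ acts on $F_\sigma$ as the multiplier
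\[
\big(\Theta_p(\zeta)-\Theta_p(\zeta_*)\big)\,\psi_0\Big(\frac{\zeta-\zeta_*}{\eps\theta}\Big).
\]
Its convolution kernel is bounded by $C\eps\theta\jb p^{C}\kappa^n\jb{\kappa z}^{-n-2}$, so its norm on
$L^2(\omega\,dz;H)$ is $O(\eps\theta\jb p^C)$. We may thus replace $\Theta_p(D_z/m)$ by the number
$\Theta_p(\zeta_*)$ in \eqref{main}, with a further error $O(\eps\theta I)$. Since
$|\Theta_p(\zeta_*)|\le2\theta|p|$, we may then replace $\nabla h$ by $\omega e$, with an error
$O(\theta R^{-1}\|F_\sigma\|^2)$.

\emph{The main term.} What is left is $\omega(z)$ times the following operator on $H$:
\[
\int k_p\,(p\cdot e)\,\Theta_p(\zeta_*)S_p\,dp=-i\theta|w_*|\,\Gamma(t,X,D_X/N),\qquad
\Gamma=\int_{-\alpha}^{\beta}a''(t,X,\Xi+\tau\zeta_*)[e,e]\,d\tau .
\]
Take a real function $\vartheta_0\in C_0^\infty(B(0,5/6))$ equal to $1$ for $|\xi|\le4/5$, and set
\[
\vartheta(\Xi,\zeta)=\vartheta_0(\Xi+\beta\zeta)\,\vartheta_0(\Xi-\alpha\zeta).
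\]
By \eqref{convex} and the convexity of the ball, $\Gamma\ge1/2$ on the support of
$\vartheta(\cdot,\zeta_*)$. Thus $\Gamma_1=\vartheta(\Xi,\zeta_*)(\Gamma-1/4)^{1/2}$ is a real symbol. By
\eqref{spec} and $\eps\theta\le1/20$, we have $\vartheta(\Xi,\zeta_*)=1$ on the spectrum of $F_\sigma$.
Applying \eqref{calc} to $\Gamma_1^2$, we obtain, for large $\lambda$ and every $z$,
\[
\operatorname{Re}\jb{\Gamma(t,X,D_X/N)F_\sigma(z),F_\sigma(z)}_H
\ge\Big(\frac14-\frac CN\Big)|F_\sigma(z)|_H^2\ge\frac18|F_\sigma(z)|_H^2 .
\]
Altogether,
\[
\frac{\theta I}{16}\le|\jb{[\LL,h]F_\sigma,F_\sigma}|+C\eps\theta I+C\frac\theta R\|F_\sigma\|^2 .
\]
We fix $\eps$ so that $C\eps\le1/32$. Then \eqref{upper} and $R\ls\theta$ give
\[
RI\ls\Big(\|F_\sigma\|+\frac R\theta\|\mathbf 1_{|z|\le2R}\LL F_\sigma\|\Big)^2 .
\]
The right hand side is summable in $\sigma$, by Plancherel's theorem and Lemma~\ref{le3}. Finally,
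considering $|z|\le R$ and $|z|>R$ separately, we see that $\sigma\jb{\sigma z}^{-4}\ls\omega(z)$. Hence
$\|F_\sigma\|_\sigma^2\ls\sigma^{n-1}I\ls B_\sigma^2\,RI$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr2}]
Here $n\in\{2,3\}$, and $B_\sigma=B:=\sigma_0^{n/2}$ for all $\sigma$. Put
\[
E_\sigma=\sigma^2/m,\qquad r_\sigma=(\sigma_0/\sigma)^{1/2}.
\]
Since $\sigma_0^2\ge m$ and $\sigma\le3m$, we have $1/N\ls1/E_\sigma\le r_\sigma$. Increasing $c_\sigma$, we
may assume that $c_\sigma\ge r_\sigma$. We shall show that, on $F_\sigma(0)$, the operator $L$ is elliptic
of size $E_\sigma$.

We start from $(L-K)F_\sigma=\psi_\sigma(\LL F+VF+WF)$. By \eqref{coef} and $s\le2$, we have
$\|VF\|_\sigma\ls m\sigma^{n/2-s}$. For $W$ we use
$\psi_\sigma(\ell\partial_jG)=\psi_\sigma\partial_j(\ell G)-\psi_\sigma((\partial_j\ell)G)$ together with
\eqref{coef}, and find $\|\psi_\sigma WF\|_\sigma\ls\sigma^{n/2}$. Since $m\le\sigma_0^2$,
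$m^2=\sigma_0^{2+s}$ and $n\le3$, it follows that
\begin{equation}\label{LK}
\|(L-K)F_\sigma\|_\sigma\ls\sigma^{n/2}(1+m\sigma^{-s})
=E_\sigma\sigma^{n/2}\Big(\frac m{\sigma^2}+\frac{m^2}{\sigma^{2+s}}\Big)\ls E_\sigma Br_\sigma .
\end{equation}

The symbol of $K$ is $\lambda a(t,X,\Xi+\beta\zeta)+\mu a(t,X,\Xi-\alpha\zeta)-Na(t,X,\Xi)$. By Taylor's
formula, its value at $\zeta=\theta w$ is $E_\sigma Q$, where
\[
Q(t,X,\Xi,w)=\int_0^1(1-\tau)\big(\beta a''(t,X,\Xi+\tau\beta\theta w)
+\alpha a''(t,X,\Xi-\tau\alpha\theta w)\big)[w,w]\,d\tau .
\]
Let $\widetilde\psi\in C_0^\infty(\{1/4<|w|<4\})$ be equal to $1$ on the support of $\psi$. The function
$\vartheta(\Xi,\theta w)\widetilde\psi(w)$ equals $1$ on the spectrum of $F_\sigma$, and on its support
$Q\ge|w|^2/4\ge1/64$ by \eqref{convex}. Hence $Q^{\pm1}\vartheta(\Xi,\theta w)\widetilde\psi(w)$ are
symbols in $(\Xi,w)$, with uniform bounds. Let $Q_\pm$ be the operators obtained by substituting
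$(D_X/N,D_z/\sigma)$ for $(\Xi,w)$.

These operators are superpositions of the translations $S_pT_{p'/\sigma}$, with coefficients that
are Lipschitz in $(t,X)$, independent of $z$, and rapidly decreasing in $(p,p')$. The proof of
\eqref{calc} therefore applies to the norm $\|\cdot\|_\sigma$, with errors $O(1/N)$. In this norm,
\[
Q_\pm=O(1),\qquad[L,Q_-]=O(1),\qquad Q_-Q_+F_\sigma=F_\sigma+O(B/N),\qquad
KF_\sigma=E_\sigma Q_+F_\sigma .
\]
With \eqref{LK} and Proposition~\ref{pr1}, we deduce that
\[
\|LF_\sigma\|_\sigma\ls E_\sigma Bc_\sigma,\qquad
\|LQ_-F_\sigma-E_\sigma F_\sigma\|_\sigma\ls B+E_\sigma Br_\sigma+E_\sigma B/N\ls E_\sigma Br_\sigma .
\]
All these functions have their spectrum in $z$ in the ball of radius $4\sigma$, so \eqref{trace} applies.
Moreover $L^*-L=O(1)$ on $H$. Thus $Y_\sigma=F_\sigma(0)$ and $\widetilde Y_\sigma=(Q_-F_\sigma)(0)$
satisfy
\[
|Y_\sigma|_H+|\widetilde Y_\sigma|_H+E_\sigma^{-1}|L^*Y_\sigma|_H\ls Bc_\sigma,\qquad
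|Y_\sigma-E_\sigma^{-1}L\widetilde Y_\sigma|_H\ls Br_\sigma .
\]
For $\sigma'\le\sigma$ we conclude that
\[
|\jb{Y_\sigma,Y_{\sigma'}}_H|\le E_\sigma^{-1}|\jb{\widetilde Y_\sigma,L^*Y_{\sigma'}}_H|+CB^2r_\sigma
\ls B^2\Big(\frac{\sigma'^2}{\sigma^2}\,c_\sigma c_{\sigma'}+r_\sigma\Big).
\]
The sum over all such pairs is $O(B^2)$, by Schur's lemma and the bound
$\sum_\sigma r_\sigma\log(\sigma/\sigma_0)\ls1$.
\end{proof}

\section{Linear Estimates and Optimality}
\begin{proof}[Proof of \eqref{lin} and \eqref{lin2}]
By interpolation with \eqref{sup} and with the trivial $L^2$ bound, it suffices to prove \eqref{lin}
for $q=\max(4,q_s)$. If $\varrho\le0$, then $q=4$, and the estimate is \eqref{bilin} with $\mu=\lambda$
and $f_1=f_2$.

Suppose now that $\varrho>0$. Then $q=q_s>4$, we have $nq/2=2n+2\varrho$, and \eqref{lin} reads
$\int|\chi_\lambda f|^q\ls\lambda^{2/s}$. The term $U^e$ of Lemma~\ref{le1} satisfies a better bound, so
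it is enough to treat $u=U_j$.

We apply \eqref{dec} with $v=u$ and $\mu=\lambda$, and evaluate at $z=0$. Grouping together the terms
with the same $\sigma$, we obtain $u^2=\sum_{\sigma\ge\sigma_0}Z_\sigma$, where by Proposition~\ref{pr1}
and \eqref{trace},
\[
\|Z_\sigma\|_{L^2}\le c_\sigma m^{1/s}\sigma^{-\varrho},\qquad\sum_\sigma c_\sigma^2\ls1 .
\]
Here $Z_\sigma=0$ and $c_\sigma=0$ for $\sigma>3m$. Each $Z_\sigma(t,X)$ is the integral of
$u(t,X+z/2)\,u(t,X-z/2)$ against a function of $z$ that is $O(\sigma^n)$. Hence $|Z_\sigma|\ls\sigma^n$, by
\eqref{first} and the Cauchy--Schwarz inequality.

For $\tau=2^j\sigma_0$, $j\ge0$, we thus have $\sum_{\sigma\le\tau}|Z_\sigma|\le C_1\tau^n$, and Chebyshev's
inequality gives
\[
\operatorname{meas}\{|u|^2>2C_1\tau^n\}\ls\tau^{-2n}\Big(\sum_{\sigma>\tau}\|Z_\sigma\|_{L^2}\Big)^2
\le m^{2/s}\tau^{-nq/2}\,\widetilde c_\tau^{\,2},\qquad
\widetilde c_\tau=\sum_{\sigma>\tau}(\tau/\sigma)^\varrho c_\sigma .
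\]
By Young's inequality, $\sum_\tau\widetilde c_\tau^{\,2}\ls1$. So the integral of $|u|^q$ over
$\{|u|^2>2C_1\sigma_0^n\}$ is $O(m^{2/s})$. Over the complementary set it is at most
$C\sigma_0^{2\varrho}\|u^2\|_{L^2}^2\ls m^{2/s}$.
\end{proof}

We end with the optimality statements, for which we take $\chi\ge1$ on $[-1,1]$ and $\mu=\lambda$. A
normalized zonal harmonic on $\mathbb S^d$ has size $\lambda^{(d-1)/2}$ on a ball of radius $c/\lambda$.
It therefore saturates \eqref{lin}, and also \eqref{bilin} when $d\ge2+2/s$.

The other exponents are attained by examples of the type introduced by Smith and Sogge \cite{SS94}.
On the torus $\R_t/2\pi\mathbb Z\times(\R/2\pi\mathbb Z)^n_x$, take a $C^s$ metric that is independent of
$t$ and equal to $(1+|x|^s)^{-1}dt^2+dx^2$ near $x=0$. Let $\Phi$ be the ground state of
$-\Delta_x+|x|^s$ on $\R^n$, with eigenvalue $E$; it decays exponentially, together with its gradient.
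For a large integer $j$ and a cutoff $\varphi$ equal to $1$ near $x=0$, set
\[
u=e^{ijt}\varphi(x)\,\Phi\big(j^{\frac2{2+s}}x\big),\qquad\lambda^2=j^2+Ej^{\frac4{2+s}} .
\]
Near $x=0$, the operator $\Delta$ equals $\Delta_x+(1+|x|^s)\partial_t^2$ plus a bounded vector field in
$x$. Hence $\|(\Delta+\lambda^2)u\|_{L^2}\ls\lambda^{2/3}\|u\|_{L^2}$.

It follows that the spectral projection $\widetilde u$ of $u$ on $[\lambda-1,\lambda+1]$ satisfies
$\|u-\widetilde u\|_{L^2}\ls\lambda^{-1/3}\|u\|_{L^2}$. So $\widetilde u$ has a fixed proportion of its mass
in the tube $|x|\le\lambda^{-2/(2+s)}$, and H\"older's inequality gives
\[
\|\widetilde u\|_{L^q}\ge c\,\lambda^{\frac{2(d-1)}{2+s}\left(\frac12-\frac1q\right)}\|\widetilde u\|_{L^2},
\qquad q\ge2 .
\]
Since $\widetilde u=\chi_\lambda f$ with $\|f\|_{L^2}\le\|\widetilde u\|_{L^2}$, this saturates \eqref{lin2}.
Taking $q=4$, it also saturates \eqref{bilin} when $d\le2+2/s$. Theorems~\ref{th1} and~\ref{th2} are
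proved. \qed

\begin{thebibliography}{99}
\bibitem{BSS} M. D. Blair, H. F. Smith, C. D. Sogge, On multilinear spectral cluster estimates for
manifolds with boundary, Math. Res. Lett. 15 (2008).
\bibitem{BGT04} N. Burq, P. G\'erard, N. Tzvetkov, Multilinear eigenfunction estimates for the Laplace
spectral projectors on compact manifolds, arXiv:math/0310018.
\bibitem{BGT05} N. Burq, P. G\'erard, N. Tzvetkov, Multilinear eigenfunction estimates and global
existence for the three dimensional nonlinear Schr\"odinger equations, Ann. Sci. \'Ec. Norm.
Sup\'er. 38 (2005).
\bibitem{CM} R. R. Coifman, Y. Meyer, Commutateurs d'int\'egrales singuli\`eres et op\'erateurs
multilin\'eaires, Ann. Inst. Fourier 28 (1978), no. 3, 177--202.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and
scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl.
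Math. 57 (2004).
\bibitem{Da} E. B. Davies, Heat Kernels and Spectral Theory, Cambridge University Press, 1989.
\bibitem{DZZ} Y. Deng, Y. Zhang, Z. Zhao, Sharp bilinear eigenfunction estimate,
$L^\infty_{x_2}L^p_{t,x_1}$-type Strichartz estimate, and energy-critical NLS, preprint, 2025.
\bibitem{GZZ} S. Gan, C. Zhang, Z. Zhu, Sharp endpoint multilinear estimates for oscillatory
integrals and spectral clusters, arXiv:2606.26550.
\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order,
2nd ed., Springer, 1983.
\bibitem{IT} M. Ifrim, D. Tataru, Global solutions for cubic quasilinear Schr\"odinger flows in two
and higher dimensions, arXiv:2404.09970.
\bibitem{KST1} H. Koch, H. F. Smith, D. Tataru, Sharp $L^q$ bounds on spectral clusters for H\"older
metrics, Math. Res. Lett. 14 (2007), 77--85.
\bibitem{KST2} H. Koch, H. F. Smith, D. Tataru, Sharp $L^p$ bounds on spectral clusters for Lipschitz
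metrics, Amer. J. Math. 136 (2014); arXiv:1207.2417.
\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm.
Sup\'er. 42 (2009).
\bibitem{Sm1} H. F. Smith, Spectral cluster estimates for $C^{1,1}$ metrics, Amer. J. Math. 128
(2006), 1069--1103.
\bibitem{Sm2} H. F. Smith, Sharp $L^2\to L^q$ bounds on spectral projectors for low regularity
metrics, Math. Res. Lett. 13 (2006).
\bibitem{SS94} H. F. Smith, C. D. Sogge, On Strichartz and eigenfunction estimates for low regularity
metrics, Math. Res. Lett. 1 (1994).
\bibitem{SS07} H. F. Smith, C. D. Sogge, On the $L^p$ norm of spectral clusters for compact manifolds
with boundary, Acta Math. 198 (2007).
\bibitem{So} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic
operators on compact manifolds, J. Funct. Anal. 77 (1988).
\bibitem{Ta} M. E. Taylor, Pseudodifferential Operators and Nonlinear PDE, Birkh\"auser, 1991.
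\end{thebibliography}

\end{document}
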